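\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Leray}{\mathbb{P}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dx}{\,{\rm d}\xx}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{C^\infty_{\rm c}}
\newcommand{\Ccs}{C^\infty_{{\rm c},\sigma}}
\newcommand{\TT}{\mathcal{T}}
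\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\vphi}{\boldsymbol{\varphi}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\veta}{\boldsymbol{\eta}}
\newcommand{\vzeta}{\boldsymbol{\zeta}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Admissible weak solutions of the incompressible Euler equations in arbitrary domains with impermeable walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It was shown very recently in [J.~Demmel and E.~Wiedemann, arXiv:2612.15427] that the incompressible Euler equations on the torus have an admissible weak solution for every initial velocity of finite energy. The case of a domain with physical boundaries was left open there. We settle it for every open subset of $\R^d$, $d\geq2$, bounded or not, with no assumption on the boundary. Our solutions exert no tangential force on the wall, they agree with a Lipschitz solution as long as one exists, and their energy is non-increasing at all times. The proof combines downward jumps of the kinetic energy with a duality argument that replaces mollification in space. We also show that a corner of the wall can destroy uniqueness: the principal steady flow in a circular sector is the only admissible solution for its initial datum if and only if the opening angle is at most $\pi/2$ or equal to $\pi$.
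\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

A viscous incompressible fluid in an arbitrary container has a global weak solution obeying the energy inequality for each initial state of finite energy, see \name{Hopf}~\cite{Hopf51}. Whether the same is true of an ideal fluid has been an open problem. The energy bound gives no compactness in this case, and the known ways of circumventing this rely on the absence of walls.

Let $d\geq2$ and let $\Omega\subset\R^d$ be any non-empty open set. We study the incompressible Euler equations
\begin{align}\label{eq:euler}
\begin{split}
\partial_t\uu+\Div(\uu\otimes\uu)+\nabla p&=0,\\
\Div\uu&=0
\end{split}
\end{align}
for the velocity $\uu=\uu(t,\xx)\in\R^d$ and the pressure $p=p(t,\xx)\in\R$, where $t\geq0$ and $\xx\in\Omega$. They are supplemented by
\begin{equation}\label{eq:data}
\uu\cdot\mathbf{n}=0\ \text{ on }\partial\Omega,\qquad \uu(0,\cdot)=\uu_0 .
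\end{equation}

As usual, incompressibility and impermeability are built into the energy space. Let $\Ccs(\Omega)$ denote the smooth divergence-free fields with compact support in $\Omega$, and let $H$ be their closure in $L^2(\Omega;\R^d)$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the scalar product and norm of $L^2$, and $E(\uu):=\half\|\uu\|^2$ for the kinetic energy. Our test fields are the elements of
\[
\TT:=\big\{\vphi\in H:\ \nabla\vphi\in L^\infty(\Omega)\big\}\supset\Ccs(\Omega).
\]
If $\Omega$ is a bounded Lipschitz domain, these are the divergence-free Lipschitz fields tangent to $\partial\Omega$. The symmetric part of $\nabla\vphi$ is denoted by $D\vphi$.

\begin{defn}\label{defn:weak}
Let $\uu_0\in H$ and $T\in(0,\infty]$. A bounded, weakly continuous map $\uu:[0,T)\to H$ with $\uu(0)=\uu_0$ is a \emph{weak solution} of \eqref{eq:euler}, \eqref{eq:data} if
\begin{equation}\label{eq:weak}
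\ip{\uu(t)-\uu(s)}{\vphi}=\int_s^t\!\!\int_\Omega\uu\otimes\uu:D\vphi\dx\dd\tau\qquad\text{for all }0\leq s<t<T,\ \vphi\in\TT .
\end{equation}
It is \emph{global} if $T=\infty$, and \emph{admissible} if $E(\uu(t))\leq E(\uu_0)$ for all $t$. It satisfies the \emph{strong energy inequality} if $E(\uu(t))\leq E(\uu(s))$ for all $s\leq t$.
\end{defn}

\begin{rem}\label{rem:tests}
Often \eqref{eq:weak} is required only for $\vphi\in\Ccs(\Omega)$. Our definition is more restrictive, since it also forbids a tangential force between fluid and wall. The difference matters. With compactly supported test fields, admissible solutions need not be dissipative in the sense of \name{Lions}~\cite{Lions96}, see \name{Bardos}-\name{Sz\'ekelyhidi}-\name{Wiedemann}~\cite{BSW14}. With Definition~\ref{defn:weak}, weak-strong uniqueness holds, see Lemma~\ref{lemma:ws}.
\end{rem}

Compactness methods give weak solutions in two dimensions when the initial vorticity is suitably integrable, even in very rough domains, see \name{G\'erard-Varet}-\name{Lacave}~\cite{GL13}. The results for general data rest on the convex integration method of \name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DS09,DS10}. On the torus, \name{Wiedemann}~\cite{W11} obtained weak solutions for all $\uu_0\in H$, whose energy may however jump upwards at $t=0$. \name{Sz\'ekelyhidi}-\name{Wiedemann}~\cite{SW12} obtained admissible solutions for a dense set of data.

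Very recently, \name{Demmel}-\name{Wiedemann}~\cite{DW26} proved that on the torus an admissible solution exists for every $\uu_0\in H$, and noted that their proof extends to $\R^d$. They mollify a subsolution whose Reynolds stress is only a measure. This step breaks down near a wall, on which the measure may concentrate, and domains with physical boundaries are listed as an open problem in \cite[Sect.~1.4]{DW26}. The validity of the strong energy inequality is left open there as well. Our main result answers both questions.

\begin{thm}\label{thm:existence}
Let $\Omega\subset\R^d$, $d\geq2$, be any non-empty open set. For every $\uu_0\in H$ there is a global weak solution of \eqref{eq:euler}, \eqref{eq:data} which satisfies the strong energy inequality and is right-continuous with respect to the norm of $H$.
\end{thm}

The proof also yields the following alternative. A statement of this kind is announced for the torus in \cite[Sect.~1.3]{DW26}.

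\begin{thm}\label{thm:alternative}
Let $\Omega$ and $\uu_0$ be as in Theorem~\ref{thm:existence}. Either there is exactly one global admissible weak solution, and its energy is constant, or there are uncountably many.
\end{thm}

The shape of the wall can decide which case occurs. For $\alpha\in(0,2\pi)$ consider the planar sector and the velocity field given in polar coordinates by
\begin{equation}\label{eq:sector}
\Omega_\alpha:=\{0<r<1,\ 0<\vartheta<\alpha\},\qquad \UU_\alpha:=\nabla^\perp\big(J_\nu(jr)\sin(\nu\vartheta)\big),\qquad\nu:=\frac\pi\alpha .
\end{equation}
Here $J_\nu$ is the Bessel function and $j$ is its first positive zero, so the stream function is the principal Dirichlet eigenfunction of $\Omega_\alpha$. The field $\UU_\alpha$ is real analytic in $\Omega_\alpha$, and its vorticity is H\"older continuous up to the boundary.

\begin{thm}\label{thm:sector}
The field $\UU_\alpha$ is a steady weak solution in $\Omega_\alpha$.
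\begin{enumerate}[label=\rm(\alph*)]
\item If $\alpha\leq\pi/2$ or $\alpha=\pi$, it is the only global admissible weak solution with datum $\UU_\alpha$.
\item For every other $\alpha$, there are uncountably many global weak solutions with datum $\UU_\alpha$ which satisfy the strong energy inequality. Any two of them differ at every positive time.
\end{enumerate}
\end{thm}

In the absence of walls, non-uniqueness of admissible solutions for rough data has been shown, among others, by \name{Mengual}~\cite{Mengual24} and \name{Cheskidov}-\name{Zeng}-\name{Zhang}~\cite{CZZ26}. In Theorem~\ref{thm:sector} the only singularity is the one imposed by the corner. For uniqueness in domains with corners within the much smaller class of solutions with bounded vorticity, we refer to \name{Lacave}-\name{Zlato\v{s}}~\cite{LZ19}.

Our starting point is an idea of \name{Markfelder}-\name{Pellhammer}~\cite{MP25}, who used it against the least action admissibility principle for compressible flow. At a chosen time, one replaces an oscillating flow by its mean state and glues on a new solution starting from that state. The kinetic energy jumps downwards, which admissibility permits. We use such jumps to set energy free, and spend this energy on the errors made in regularizing the flow. Restarting at a lower energy also appears in \name{Breit}-\name{Feireisl}-\name{Hofmanov\'a}~\cite{BFH20}. The averaging of a restarted flow with the original one, and the use of a time-dependent mollification scale, are taken from \cite{DW26}. What is new is the treatment of the space variable. We never mollify in space. Instead, we construct approximate solutions against a space of test fields so large that the Hahn-Banach theorem returns an \emph{integrable} Reynolds stress, which cannot charge the wall.

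In Section~\ref{sec:relaxed} we introduce relaxed solutions, lower their energy and regularize them. Section~\ref{sec:ci} turns the outcome into weak solutions by convex integration and gluing. The three theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} comments on the mechanism and its limits.

\section{Relaxed solutions and their regularization}\label{sec:relaxed}

Throughout, $\Sym$ is the space of symmetric $d\times d$ matrices with the Frobenius norm $|\cdot|$, and $\Id$ is the identity matrix. We write $\|\cdot\|_1$ for the norm of $L^1(\Omega)$ and $\Leray$ for the orthogonal projection of $L^2$ onto $H$. By density, every gradient belonging to $L^2$ is orthogonal to $H$.

\subsection{An enlarged space of test fields}

A force together with a stress is an element of the Banach space $Y:=H\times L^1(\Omega;\Sym)$, normed by $\|(\bg,F)\|_Y:=\|\bg\|+\|F\|_1$. Its dual is $Y^*=H\times L^\infty(\Omega;\Sym)$. The pairs that do no work on test fields form the subspace
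\[
N:=\Big\{(\bg,F)\in Y:\ \ip{\bg}{\vphi}+\int_\Omega F:D\vphi\dx=0\ \text{ for all }\vphi\in\TT\Big\}.
\]
Since $(\Leray\,\Div F,F)\in N$ for all $F\in\Cc(\Omega;\Sym)$, each element $(\vphi,\Phi)$ of the annihilator $N^\perp\subset Y^*$ satisfies $\Phi=D\vphi$. Thus
\begin{equation}\label{eq:X}
N^\perp=\{(\vphi,D\vphi):\ \vphi\in X\}
\end{equation}
for a linear space $X$ with $\TT\subset X\subset H$. By construction, for any $(\bg,F)\in Y$,
\begin{equation}\label{eq:extension}
\text{if }\ \ip{\bg}{\vphi}+\int_\Omega F:D\vphi\dx=0\ \text{ for all }\vphi\in\TT,\ \text{ then the same holds for all }\vphi\in X .
\end{equation}

\begin{lemma}\label{lemma:cubic}
Every $\vphi\in X$ satisfies $\int_\Omega\vphi\otimes\vphi:D\vphi\dx=0$.
\begin{proof}
If $\vphi\in\TT$, then $\nabla|\vphi|^2\in L^2$, and the integral equals $\half\ip{\vphi}{\nabla|\vphi|^2}=0$. By polarization, the symmetric trilinear form
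\[
b(\vphi_1,\vphi_2,\vphi_3):=\int_\Omega\big(\vphi_1\otimes\vphi_2:D\vphi_3+\vphi_2\otimes\vphi_3:D\vphi_1+\vphi_3\otimes\vphi_1:D\vphi_2\big)\dx
\]
vanishes on $\TT^3$. For fixed $\vphi_2,\vphi_3\in X$, the map $\vphi_1\mapsto b(\vphi_1,\vphi_2,\vphi_3)$ has the form considered in \eqref{eq:extension}, with $\bg=\Leray(D\vphi_3\,\vphi_2+D\vphi_2\,\vphi_3)$ and $F$ the symmetric part of $\vphi_2\otimes\vphi_3$. Applying \eqref{eq:extension} to one argument after the other, we find that $b$ vanishes on $X^3$.
\end{proof}
\end{lemma}

\subsection{Relaxed solutions and downward energy jumps}

For $\vphi\in X$, let $\kappa(\vphi)$ be the essential supremum over $\Omega$ of the largest eigenvalue of $D\vphi$. It is non-negative because $\tr D\vphi=0$. The next notion is a variant of the energy-variational solutions of \name{Eiter}-\name{Lasarzik}~\cite{EL24}, with test fields in $X$.

\begin{defn}\label{defn:relaxed}
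Let $I$ be an interval and let $e:I\to\R$ be bounded and measurable. A weakly continuous map $\vv:I\to H$ is a \emph{relaxed solution with budget $e$} if $E(\vv)\leq e$ a.e.\ and
\begin{equation}\label{eq:relaxed}
\ip{\vv(t)-\vv(s)}{\vphi}\leq\int_s^t\Big[\int_\Omega\vv\otimes\vv:D\vphi\dx+2\kappa(\vphi)\big(e-E(\vv)\big)\Big]\dd\tau
\end{equation}
for all $s<t$ in $I$ and all $\vphi\in X$.
\end{defn}

Weak lower semicontinuity gives $E(\vv(t))\leq\sup e$ for every $t\in I$. In terms of the continuous non-negative quadratic form $q_{\vphi}(\vv):=\int_\Omega\vv\cdot(\kappa(\vphi)\Id-D\vphi)\vv\dx$ on $H$, inequality \eqref{eq:relaxed} reads
\begin{equation}\label{eq:convex}
\ip{\vv(t)-\vv(s)}{\vphi}+\int_s^tq_{\vphi}(\vv)\dd\tau\leq2\kappa(\vphi)\int_s^te\dd\tau .
\end{equation}

\begin{lemma}\label{lemma:basic}
\begin{enumerate}[label=\rm(\alph*)]
\item Let $\vv:I\to H$ be bounded and weakly continuous, and let $R\in L^\infty(I;L^1(\Omega;\Sym))$ with $R\geq0$. Suppose that \eqref{eq:weak} holds on $I$ with $\uu$ replaced by $\vv$ and $\uu\otimes\uu$ replaced by $\vv\otimes\vv+R$. Then $\vv$ is a relaxed solution with budget $E(\vv)+\half\int_\Omega\tr R\dx$.
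\item A relaxed solution with $E(\vv)=e$ a.e.\ satisfies \eqref{eq:weak} on $I$.
\item A budget may always be increased. Relaxed solutions on adjacent intervals that agree at the common endpoint can be concatenated.
\item Let $\vv_n$ be relaxed solutions with uniformly bounded budgets $e_n$, and let $\mu_n\geq0$ with $\sum_n\mu_n=1$. Then $\sum_n\mu_n\vv_n$ is a relaxed solution with budget $\sum_n\mu_ne_n$.
\end{enumerate}
\begin{proof}
For (a), extend the equation to $\vphi\in X$ by \eqref{eq:extension} and use $R:D\vphi\leq\kappa(\vphi)\,\tr R$. For (b), apply \eqref{eq:relaxed} to $\pm\vphi$. Part (c) is clear. Part (d) follows from \eqref{eq:convex} and the convexity of $q_{\vphi}$ and $E$, as the series converges uniformly in $H$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lemma:galerkin}
For every $\uu_0\in H$ there is a relaxed solution $\vv$ on $[0,\infty)$ with $\vv(0)=\uu_0$ and constant budget $E(\uu_0)$.
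\begin{proof}
For each finite-dimensional subspace $V\subset X$, let the $V$-valued function $\vv_V$ solve the ordinary differential equation
\[
\ip{\partial_t\vv_V}{\vphi}=\int_\Omega\vv_V\otimes\vv_V:D\vphi\dx,\qquad\ip{\vv_V(0)}{\vphi}=\ip{\uu_0}{\vphi}\qquad\text{for all }\vphi\in V .
\]
By Lemma~\ref{lemma:cubic} its energy is constant. Hence $\vv_V$ is global and $E(\vv_V)\leq E(\uu_0)$. For $\vphi\in V$ we therefore have
\begin{equation}\label{eq:galerkin}
\ip{\vv_V(t)-\vv_V(s)}{\vphi}+\int_s^tq_{\vphi}(\vv_V)\dd\tau=\kappa(\vphi)\int_s^t\|\vv_V\|^2\dd\tau\leq2\kappa(\vphi)E(\uu_0)(t-s).
\end{equation}

Direct the family of all such $V$ by inclusion. By Tychonoff's theorem, there is a subnet along which $\vv_V(t)\rightharpoonup\vv(t)$ for every $t\geq0$. Any given $\vphi\in X$ eventually lies in $V$, and from then on $t\mapsto\ip{\vv_V(t)}{\vphi}$ is Lipschitz with a constant independent of $V$. So these functions converge locally uniformly in $t$. Since $X$ is dense in $H$ and the net is bounded, the same holds for every $\vphi\in H$. Consequently $\vv$ is weakly continuous, $\vv(0)=\uu_0$, and $\vv_V\rightharpoonup\vv$ in $L^2(s,t;H)$ for all $s<t$. Now weak lower semicontinuity yields $E(\vv)\leq E(\uu_0)$ and turns \eqref{eq:galerkin} into \eqref{eq:convex}.
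\end{proof}
\end{lemma}

We call $\delta:[0,\infty)\to[0,\infty)$ a \emph{gauge} if it is bounded, continuous and non-decreasing, with $\delta(0)=0$ and $\delta(t)>0$ for $t>0$. Given a relaxed solution $\vv$ on $[0,\infty)$ with constant budget $E_0:=E(\vv(0))$, we set
\begin{equation}\label{eq:T0}
T_0(\vv):=\inf\{t\geq0:\ E(\vv(t))<E_0\}\in[0,\infty].
\end{equation}

\begin{lemma}\label{lemma:drop}
If $T_0:=T_0(\vv)<\infty$, then there are a gauge $\gamma$ and a relaxed solution $\widetilde\vv$ on $[0,\infty)$ with budget $E_0-\gamma$ such that $\widetilde\vv(0)=\vv(T_0)$.
\begin{proof}
Pick $t_n\geq T_0$, $n\geq1$, with $t_n\to T_0$ and $D_n:=E_0-E(\vv(t_n))>0$. Let $\vv_n$ equal $\vv$ on $[0,t_n]$, and continue it by a relaxed solution from Lemma~\ref{lemma:galerkin} with datum $\vv(t_n)$. Then $\vv_n$ is a relaxed solution whose budget jumps from $E_0$ down to $E_0-D_n$ at time $t_n$. By Lemma~\ref{lemma:basic}(c) and (d), the claim holds with
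\[
\widetilde\vv(t):=\sum_{n\geq1}2^{-n}\vv_n(T_0+t),\qquad\gamma(t):=\sum_{n\geq1}2^{-n}D_n\min\big\{1,(T_0+t-t_n)_+\big\}.\qedhere
\]
\end{proof}
\end{lemma}

\subsection{Passage to an integrable Reynolds stress}

\begin{defn}\label{defn:sub}
Let $\vv:[0,\infty)\to H$ be weakly continuous, and continuous in norm on $(0,\infty)$. Let $R\in C((0,\infty);L^1(\Omega;\Sym))$ with $R\geq0$, and suppose that
\[
\EE[\vv,R](t):=E(\vv(t))+\half\int_\Omega\tr R(t)\dx
\]
is bounded. We call $(\vv,R)$ a \emph{subsolution with error} $(\bg,F)\in C((0,\infty);Y)$ if
\begin{equation}\label{eq:sub}
\frac{\rm d}{{\rm d}t}\ip{\vv}{\vphi}=\int_\Omega(\vv\otimes\vv+R+F):D\vphi\dx+\ip{\bg}{\vphi}\qquad\text{for all }t>0,\ \vphi\in\TT .
\end{equation}
If the error is zero, we simply speak of a \emph{subsolution}.
\end{defn}

Small errors can be removed at a small cost in energy.

\begin{lemma}\label{lemma:absorb}
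Let $\delta\leq1$ be a gauge, and let $(\vv,R)$ be a subsolution with an error satisfying $\|(\bg,F)(t)\|_Y\leq\exp(-t)\,\delta(t)$. Then there is a subsolution $(\widehat\vv,\widehat R)$ with $\widehat\vv(0)=\vv(0)$ and
\[
\|\widehat\vv-\vv\|\leq\delta,\qquad\|\widehat R-R\|_1+\big|\EE[\widehat\vv,\widehat R]-\EE[\vv,R]\big|\leq C\delta\qquad\text{on }(0,\infty).
\]
The constant $C$ depends only on $d$ and an upper bound for $\sup_t\|\vv(t)\|$.
\begin{proof}
Set
\[
\widehat\vv(t):=\vv(t)-\int_0^t\bg\dd\tau,\qquad G:=F+\vv\otimes\vv-\widehat\vv\otimes\widehat\vv,\qquad\widehat R:=R+G+|G|\,\Id .
\]
As $\delta$ is non-decreasing, $\|\widehat\vv-\vv\|\leq\delta$, and hence $\|G\|_1\leq(2+2\|\vv\|)\delta$. This gives the estimates. Moreover $\widehat R\geq0$, and $(\widehat\vv,\widehat R)$ satisfies \eqref{eq:sub} with zero error because $\Id:D\vphi=0$.
\end{proof}
\end{lemma}

The following proposition is the step at which the boundary is overcome.

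\begin{prop}\label{prop:regularize}
Let $E_0>0$, let $\gamma$ be a gauge, and let $\vv$ be a relaxed solution on $[0,\infty)$ with budget $e:=E_0-\gamma$. Then there is a subsolution $(\widehat\vv,\widehat R)$ with $\widehat\vv(0)=\vv(0)$ and $\EE[\widehat\vv,\widehat R]\leq E_0-\half\gamma$.
\begin{proof}
\emph{Step 1: Averaging in time.} Fix $\varrho\in\Cc((0,1))$ with $\varrho\geq0$ and $\int\varrho=1$. Put
\[
h(t):=\frac1{4E_0}\int_0^t\gamma\dd\tau,\qquad\sigma_r(t):=t+rh(t)\quad\text{for }r\in(0,1),
\]
so that $\sigma_r(t)\geq t$ and $\sigma_r'=1+rh'\geq1$. Define
\begin{align*}
\overline\vv(t)&:=\int_0^1\vv(\sigma_r(t))\,\varrho(r)\dd r,\\
M(t)&:=\int_0^1\sigma_r'(t)\,(\vv\otimes\vv)(\sigma_r(t))\,\varrho(r)\dd r,\\
m(t)&:=\int_0^1\sigma_r'(t)\,\big(e-E(\vv)\big)(\sigma_r(t))\,\varrho(r)\dd r .
\end{align*}
Taking $\sigma_r(t)$ as the variable of integration shows that $\overline\vv\in C^1((0,\infty);H)$, that $M\in C((0,\infty);L^1)$, and that $m$ is continuous and non-negative on $(0,\infty)$. At $t=0$ the map $\overline\vv$ is weakly continuous with value $\vv(0)$. Jensen's inequality and $\sigma_r'\geq1$ give $M\geq\overline\vv\otimes\overline\vv$. Since $e$ is non-negative and non-increasing,
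\begin{equation}\label{eq:budget}
\half\int_\Omega\tr M\dx+m\leq(1+h')\,e\leq E_0-\tfrac34\gamma .
\end{equation}
Now write \eqref{eq:relaxed} on the interval $[\sigma_r(s),\sigma_r(t)]$, change variables by means of $\sigma_r$, and integrate against $\varrho(r)\dd r$. Dividing by $t-s$ and letting $s\to t$, we arrive at
\begin{equation}\label{eq:pointwise}
\ip{\partial_t\overline\vv(t)}{\vphi}-\int_\Omega M(t):D\vphi\dx\leq2\kappa(\vphi)\,m(t)\qquad\text{for all }t>0,\ \vphi\in X .
\end{equation}

\emph{Step 2: Separation.} Fix $t>0$ and let
\[
y(t):=\big(\partial_t\overline\vv(t),-M(t)\big)\in Y,\qquad P(t):=\Big\{S\in L^1(\Omega;\Sym):\ S\geq0,\ \half\int_\Omega\tr S\dx\leq m(t)\Big\}.
\]
We claim that $y(t)$ lies in the closure of the convex set $(\{0\}\times P(t))+N$. If not, the Hahn-Banach theorem provides an element of $Y^*$ whose value at $y(t)$ exceeds its supremum over this set. Being bounded above on the subspace $N$, it belongs to $N^\perp$. By \eqref{eq:X} it equals $(\vphi,D\vphi)$ with $\vphi\in X$, and thus
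\begin{equation}\label{eq:separation}
\sup_{S\in P(t)}\int_\Omega S:D\vphi\dx<\ip{\partial_t\overline\vv(t)}{\vphi}-\int_\Omega M(t):D\vphi\dx .
\end{equation}
For each $\eps>0$ there are a unit vector $\vxi$ and a set $A\subset\Omega$ of finite positive measure on which $\vxi\cdot D\vphi\,\vxi>\kappa(\vphi)-\eps$. The choice $S=2m(t)|A|^{-1}\mathbf{1}_A\,\vxi\otimes\vxi$ shows that the left-hand side of \eqref{eq:separation} is at least $2\kappa(\vphi)m(t)$. This contradicts \eqref{eq:pointwise} and proves the claim.

\emph{Step 3: A continuous choice.} Let $\delta:=c\gamma$ with a small constant $c>0$. By Step~2, for each $t_0>0$ there are $S\in L^1(\Omega;\Sym)$ with $S\geq0$ and $n\in N$ such that
\begin{equation}\label{eq:selection}
\|y(t)-(0,S)-n\|_Y<\exp(-t)\,\delta(t),\qquad\half\int_\Omega\tr S\dx<m(t)+\delta(t)
\end{equation}
at $t=t_0$. By continuity, \eqref{eq:selection} persists for $t$ near $t_0$. These conditions are convex in $(S,n)$. A locally finite partition of unity on $(0,\infty)$ therefore yields continuous maps $t\mapsto S(t)\geq0$ and $t\mapsto n(t)\in N$ satisfying \eqref{eq:selection} for all $t>0$.

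Set $(\bg,F):=y-(0,S)-n$ and $R:=M-\overline\vv\otimes\overline\vv+S\geq0$. By the definition of $N$, the pair $(\overline\vv,R)$ is a subsolution with error $(\bg,F)$. By \eqref{eq:budget} and \eqref{eq:selection} we have $\EE[\overline\vv,R]\leq E_0-\frac34\gamma+\delta$. If $c$ is small enough, Lemma~\ref{lemma:absorb} completes the proof.
\end{proof}
\end{prop}

\section{Convex integration and gluing}\label{sec:ci}

Our subsolutions are merely integrable in space, so we give a complete proof of the convex integration statement that we need. It uses concentrated waves, in the spirit of \name{Buckmaster}-\name{Vicol}~\cite{BV19} and \name{Modena}-\name{Sz\'ekelyhidi}~\cite{MS18}. Such waves hardly interact with a given $L^2$ field. Each of them has compact support in $\Omega$.

\begin{lemma}\label{lemma:wave}
Let $J\subset(0,\infty)$ be a compact interval and let $a\in\Cc((0,\infty)\times\Omega)$ be supported in $J\times\Omega$. Let $\vxi\in\R^d$ be a unit vector, $\KK\subset L^2(\Omega;\R^d)$ a compact set, and $\eps>0$. Then there are a divergence-free field $\ww\in\Cc((0,\infty)\times\Omega;\R^d)$ and $(\bg,F)\in C((0,\infty);Y)$, both vanishing for $t\notin J$, such that
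\begin{equation}\label{eq:wave}
\ip{\partial_t\ww}{\vphi}=\int_\Omega\big(\ww\otimes\ww-a^2\,\vxi\otimes\vxi+F\big):D\vphi\dx+\ip{\bg}{\vphi}\qquad\text{for all }\vphi\in\TT,
\end{equation}
and such that at every time each of the quantities
\[
\|(\bg,F)\|_Y,\qquad\|\ww\|_1,\qquad\big|\|\ww\|^2-\|a\|^2\big|,\qquad\sup_{\zz\in\KK}\int_\Omega|\zz||\ww|\dx
\]
is at most $\eps$.
\begin{proof}
Let $A:=1+\max_t(\|a\|+\|a\|_1)$. Since $\KK$ is compact, there is $\Lambda\geq1$ with $\|\zz\mathbf{1}_{\{|\zz|>\Lambda\}}\|\leq\eps/(4A)$ for all $\zz\in\KK$. Choose a smooth $1$-periodic function $f$ with
\[
\int_0^1f=0,\qquad\int_0^1f^2=1,\qquad\int_0^1|f|\leq\frac\eps{4A\Lambda},
\]
and a unit vector $\veta\perp\vxi$. For a smooth $1$-periodic function $k$, write $k_\lambda(\xx):=k(\lambda\veta\cdot\xx)$. If $k$ has mean zero, let $k^\sharp$ be a periodic primitive. Define
\[
\ww:=\lambda^{-1}\Div\big[a\,(f^\sharp)_\lambda\,(\vxi\otimes\veta-\veta\otimes\vxi)\big].
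\]
This field is divergence-free because the matrix is antisymmetric. Below, $O(\lambda^{-1})$ denotes smooth terms supported in ${\rm supp}\,a$ and uniformly bounded by a multiple of $\lambda^{-1}$. We have
\[
\ww=af_\lambda\vxi+O(\lambda^{-1}),\qquad\partial_t\ww=(\partial_ta)f_\lambda\vxi+O(\lambda^{-1}).
\]
As $\lambda\to\infty$, it follows that $\|\ww\|^2\to\|a\|^2$ and $\|\ww\|_1\to\|a\|_1\int_0^1|f|$, uniformly in $t$. For large $\lambda$ we thus have $\|\ww\|\leq A$ and $\|\ww\|_1\leq\eps/(2\Lambda)$. Splitting according to whether $|\zz|\leq\Lambda$ gives $\int_\Omega|\zz||\ww|\dx\leq\eps/2+\eps/4$ for all $\zz\in\KK$.

It remains to verify \eqref{eq:wave}. We have $\ww\otimes\ww-a^2\vxi\otimes\vxi=a^2(f^2-1)_\lambda\,\vxi\otimes\vxi+O(\lambda^{-1})$, and since $\vxi\cdot\veta=0$,
\[
\int_\Omega a^2(f^2-1)_\lambda\,\vxi\otimes\vxi:D\vphi\dx=-\int_\Omega(\vxi\cdot\nabla a^2)\,(f^2-1)_\lambda\,\vxi\cdot\vphi\dx .
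\]
So it suffices to treat two terms of the form $\int_\Omega b\,k_\lambda\vxi\cdot\vphi\dx$, where $k$ has mean zero and $b$ is smooth and supported in ${\rm supp}\,a$. For such terms,
\[
b\,k_\lambda\vxi=\Div\big[\lambda^{-1}b\,(k^\sharp)_\lambda(\vxi\otimes\veta+\veta\otimes\vxi)\big]+O(\lambda^{-1}).
\]
We integrate by parts and apply $\Leray$ to the vector-valued remainders. This gives \eqref{eq:wave} with $\|(\bg,F)\|_Y\leq C\lambda^{-1}$, which is at most $\eps$ for large $\lambda$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lemma:stage}
For every subsolution $(\vv,R)$ and every gauge $\delta$ there is a subsolution $(\widehat\vv,\widehat R)$ with $\widehat\vv(0)=\vv(0)$ such that, on $(0,\infty)$,
\[
\int_\Omega\tr\widehat R\dx\leq\delta,\qquad\big|\EE[\widehat\vv,\widehat R]-\EE[\vv,R]\big|\leq\delta,\qquad\|\widehat\vv-\vv\|^2\leq2\int_\Omega\tr R\dx+\delta .
\]
\begin{proof}
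Let $\omega(t):=c\exp(-t)\,\delta(t)$, where $c>0$ is small and in particular $6c\delta\leq1$.

Every positive semidefinite $S\in L^1(\Omega;\Sym)$ is an $L^1$ limit of finite sums of terms $b^2\vxi\otimes\vxi$ with $b\in\Cc(\Omega)$ and $|\vxi|=1$. Indeed, one approximates $S$ by simple functions, diagonalizes their values, and approximates indicator functions in $L^2$. We combine this with the continuity of $R$ and a locally finite smooth partition $\sum_i\chi_i(t)^2=1$ of $(0,\infty)$. The result is a sequence of unit vectors $\vxi_i$ and of functions $a_i\in\Cc((0,\infty)\times\Omega)$ supported in $J_i\times\Omega$, where the compact intervals $J_i$ form a locally finite family in $(0,\infty)$, such that
\[
\Big\|R-\sum_ia_i^2\,\vxi_i\otimes\vxi_i\Big\|_1\leq\omega\qquad\text{on }(0,\infty).
\]

For $i=1,2,\dots$ in turn, let $\ww_i$ and $(\bg_i,F_i)$ be given by Lemma~\ref{lemma:wave} for $J_i$, $a_i$, $\vxi_i$ and
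\[
\eps_i:=2^{-i}\min_{J_i}\omega,\qquad\KK_i:=\vv(J_i)\cup\ww_{<i}(J_i),\qquad\text{where }\ww_{<i}:=\sum_{l<i}\ww_l .
\]
The sum $\ww:=\sum_i\ww_i$ is locally finite, and $\sum_i\eps_i\mathbf{1}_{J_i}\leq\omega$. Expanding the square, we obtain
\begin{equation}\label{eq:stage}
\|\ww\|_1\leq\omega,\qquad|\ip{\vv}{\ww}|\leq\omega,\qquad\Big|\|\ww\|^2-\int_\Omega\tr R\dx\Big|\leq(3+\sqrt d\,)\,\omega .
\end{equation}
In particular $\ww(t)\rightharpoonup0$ as $t\to0$, and we set $\ww(0):=0$. Adding \eqref{eq:sub} and \eqref{eq:wave}, we see that $(\vv+\ww,0)$ is a subsolution with error $\bg=\sum_i\bg_i$ and
\[
F=R-\sum_ia_i^2\,\vxi_i\otimes\vxi_i+\sum_i\Big[F_i-(\vv+\ww_{<i})\otimes\ww_i-\ww_i\otimes(\vv+\ww_{<i})\Big].
\]
Here $\|(\bg,F)\|_Y\leq6\omega$. By \eqref{eq:stage}, we also have $|E(\vv+\ww)-\EE[\vv,R]|\leq C\omega$. Lemma~\ref{lemma:absorb} with the gauge $6c\delta$ now gives the assertion, provided $c$ is small enough in terms of $d$, $\sup\delta$ and $\sup\EE[\vv,R]$.
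\end{proof}
\end{lemma}

\begin{prop}\label{prop:ci}
Let $(\vv,R)$ be a subsolution. Let $e:(0,\infty)\to\R$ be bounded and continuous, with $e-\EE[\vv,R]\geq\gamma$ for some gauge $\gamma$. Then there is a global weak solution $\uu$ with $\uu(0)=\vv(0)$ and $E(\uu(t))=e(t)$ for every $t>0$.
\begin{proof}
Fix $b\in\Cc(\Omega)$ with $b\geq0$ and $\int_\Omega b\dx=1$. Put $\gamma_n:=4^{-n}\gamma$ and $(\vv_0,R_0):=(\vv,R)$. Suppose that $(\vv_n,R_n)$ is a subsolution with $e-\EE[\vv_n,R_n]\geq\gamma_n$, and let
\[
\widetilde R_n:=R_n+\frac2d\Big(e-\EE[\vv_n,R_n]-\half\gamma_n\Big)\,b\,\Id .
\]
Then $(\vv_n,\widetilde R_n)$ is a subsolution with $\EE[\vv_n,\widetilde R_n]=e-\half\gamma_n$. Applying Lemma~\ref{lemma:stage} to it with $\delta=\gamma_{n+1}$, we obtain a subsolution $(\vv_{n+1},R_{n+1})$ with the same initial value and
\[
\gamma_{n+1}\leq e-\EE[\vv_{n+1},R_{n+1}]\leq3\gamma_{n+1},\qquad\int_\Omega\tr R_{n+1}\dx\leq\gamma_{n+1}.
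\]
So the iteration can be continued, and $0\leq e-E(\vv_{n+1})\leq\gamma_n$. For $n\geq1$ it follows that $\half\int_\Omega\tr\widetilde R_n\dx\leq\gamma_{n-1}$, and hence $\|\vv_{n+1}-\vv_n\|^2\leq5\gamma_{n-1}$.

Thus $\vv_n$ converges in $H$, uniformly on $[0,\infty)$, to a weakly continuous limit $\uu$ with $E(\uu)=e$ on $(0,\infty)$. Moreover $R_n\to0$ in $L^1(\Omega)$, uniformly in time. Passing to the limit in the time-integrated form of \eqref{eq:sub} gives \eqref{eq:weak} for $s>0$. The case $s=0$ follows by weak continuity.
\end{proof}
\end{prop}

We can now attach a convex integration solution to the part of a relaxed solution that precedes its first loss of energy.

\begin{cor}\label{cor:gluing}
Let $\uu_0\in H$ and $E_0:=E(\uu_0)$. Let $\vv$ be a relaxed solution on $[0,\infty)$ with $\vv(0)=\uu_0$ and budget $E_0$, and let $T_0:=T_0(\vv)$ be given by \eqref{eq:T0}.
\begin{enumerate}[label=\rm(\alph*)]
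\item If $T_0>0$, then $\vv$ is a weak solution on $[0,T_0)$ with constant energy.
\item If $T_0<\infty$, then there is a gauge $\gamma$ such that for every $\theta\in[0,\frac14]$ there is a global admissible weak solution $\uu_\theta$ with
\[
\uu_\theta=\vv\ \text{ on }[0,T_0],\qquad E(\uu_\theta(t))=E_0-\theta\gamma(t-T_0)\ \text{ for all }t>T_0 .
\]
\end{enumerate}
\begin{proof}
Part (a) is Lemma~\ref{lemma:basic}(b). In case (b) we have $E_0>0$. Lemma~\ref{lemma:drop} and Proposition~\ref{prop:regularize} yield a gauge $\gamma$ and a subsolution with initial value $\vv(T_0)$ and energy at most $E_0-\half\gamma$. Proposition~\ref{prop:ci}, used with $e=E_0-\theta\gamma$ and the gauge $\frac14\gamma$, gives a weak solution with datum $\vv(T_0)$ and energy $e$ at positive times. We shift it in time by $T_0$ and concatenate it with $\vv|_{[0,T_0]}$. The resulting map is weakly continuous, satisfies \eqref{eq:weak} on both pieces and hence on $[0,\infty)$, and its energy never exceeds $E_0$.
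\end{proof}
\end{cor}

\section{Proof of Theorems \ref{thm:existence}, \ref{thm:alternative} and \ref{thm:sector}}\label{sec:proofs}

\subsection{Existence and the alternative}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We first note that every datum in $H$ has a weak solution of constant energy on some interval $[0,T)$ with $T>0$. Indeed, take $\vv$ from Lemma~\ref{lemma:galerkin}. If $T_0(\vv)>0$, use Corollary~\ref{cor:gluing}(a). If $T_0(\vv)=0$, use Corollary~\ref{cor:gluing}(b) with $\theta=0$.

Consider all weak solutions with datum $\uu_0$, defined on intervals $[0,T)$, whose energy is non-increasing and right-continuous. This set is non-empty, and we order it by extension. The union of a chain is an upper bound for it, so by Zorn's lemma there is a maximal element $\uu:[0,T)\to H$.

Suppose $T<\infty$. The map $\uu$ is bounded, and by \eqref{eq:weak} the function $t\mapsto\ip{\uu(t)}{\vphi}$ is Lipschitz for all $\vphi$ in the dense set $\TT$. Hence $\uu(t)$ has a weak limit $\uu_T$ as $t\to T$, and $E(\uu_T)\leq\inf_{t<T}E(\uu(t))$. Gluing on a solution of constant energy with datum $\uu_T$ gives a proper extension, whose energy can only jump downwards at time $T$. This contradicts maximality, so $T=\infty$. Finally, weak continuity and right-continuity of the energy imply right-continuity in norm.
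\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alternative}]
Let $\mathcal{R}$ be the set of relaxed solutions on $[0,\infty)$ with datum $\uu_0$ and budget $E(\uu_0)$. By Lemmas~\ref{lemma:basic} and~\ref{lemma:galerkin}, it is non-empty and convex, and it contains every global admissible weak solution. If $T_0(\vv)<\infty$ for some $\vv\in\mathcal{R}$, then the solutions $\uu_\theta$ from Corollary~\ref{cor:gluing}(b) are pairwise distinct. Otherwise every element of $\mathcal{R}$ has constant energy $E(\uu_0)$. As $E$ is strictly convex, $\mathcal{R}$ then has only one element, which is a weak solution by Corollary~\ref{cor:gluing}(a).
\end{proof}

\subsection{Weak-strong uniqueness}

The relative energy argument below is classical, cf.~\cite{Lions96}. We include it to show that our class of test fields makes it work in any domain.

\begin{lemma}\label{lemma:ws}
Let $\UU\in C^1([0,T];H)$ satisfy \eqref{eq:weak} on $[0,T]$, and let $\nabla\UU\in C([0,T];L^\infty(\Omega))$. Then every global admissible weak solution $\uu$ with datum $\UU(0)$ equals $\UU$ on $[0,T]$.
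\begin{proof}
We have $(\UU\cdot\nabla)\UU=2D\UU\,\UU-\half\nabla|\UU|^2$, with all terms in $L^2$. Therefore
\[
\ip{\partial_t\UU}{\vphi}=-2\int_\Omega\UU\otimes\vphi:D\UU\dx,
\]
first for $\vphi\in\Ccs(\Omega)$ and then, by density, for all $\vphi\in H$. By Lemma~\ref{lemma:cubic}, $E(\UU)$ is constant. Since $\UU(t)\in\TT$, we may use \eqref{eq:weak} for $\uu$ with $\vphi=\UU(t_i)$ on the intervals $[t_{i-1},t_i]$ of a partition of $[0,t]$. Refining the partition and using Lemma~\ref{lemma:cubic} once more gives
\begin{align*}
\ip{\uu(t)}{\UU(t)}-\|\UU(0)\|^2&=\int_0^t\Big[\int_\Omega\uu\otimes\uu:D\UU\dx+\ip{\partial_t\UU}{\uu}\Big]\dd\tau\\
&=\int_0^t\!\!\int_\Omega(\uu-\UU)\otimes(\uu-\UU):D\UU\dx\dd\tau .
\end{align*}
By admissibility, $\half\|\uu(t)-\UU(t)\|^2\leq\int_0^t\|D\UU\|_{L^\infty}\|\uu-\UU\|^2\dd\tau$, and Gr\"onwall's lemma applies.
\end{proof}
\end{lemma}

\subsection{The flow in a sector}

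\begin{proof}[Proof of Theorem~\ref{thm:sector}]
Write $\Omega=\Omega_\alpha$, $\UU=\UU_\alpha=\nabla^\perp\psi$ and $E_0=E(\UU)$, and note that $\nu>\half$.

\emph{Step 1: Steadiness and part (a).} With $z=x_1+{\rm i}x_2$, the power series of $J_\nu$ gives
\begin{equation}\label{eq:bessel}
\psi=G(|\xx|^2)\,{\rm Im}\,z^\nu,\qquad\text{where $G$ is entire and }G(0)>0 .
\end{equation}
Hence $|\UU|\leq Cr^{\nu-1}$ and $|\nabla\UU|\leq Cr^{\nu-2}$. Since $\psi\in H^1_0(\Omega)$, we have $\UU\in H$. From $-\Delta\psi=j^2\psi$ we get $(\UU\cdot\nabla)\UU=\nabla B$ with $B=\half(|\UU|^2+j^2\psi^2)$. The function $r^{2\nu-3}$ is integrable over $\Omega$, so $\UU\otimes\UU$ and $B$ belong to $W^{1,1}(\Omega)$. The domain $\Omega$ is Lipschitz, and both $\UU$ and $\vphi\in\TT$ are tangent to its boundary. The divergence theorem therefore yields
\begin{equation}\label{eq:steady}
\int_\Omega\UU\otimes\UU:D\vphi\dx=-\int_\Omega\nabla B\cdot\vphi\dx=0\qquad\text{for all }\vphi\in\TT .
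\end{equation}
Thus $\UU$ is a steady weak solution. If $\nu\geq2$ or $\nu=1$, then $\nabla\UU$ is bounded by \eqref{eq:bessel}, and (a) follows from Lemma~\ref{lemma:ws}.

\emph{Step 2: Stresses that extract energy.} From now on $\nu<2$ and $\nu\neq1$. Let $\UU_*:=G(0)\nabla^\perp{\rm Im}\,z^\nu$ on the infinite cone $\{0<\vartheta<\alpha\}$. By \eqref{eq:bessel}, $\ell^{2-\nu}(D\UU)(\ell\xx)\to D\UU_*(\xx)$ locally uniformly in this cone as $\ell\to0$. The matrix $D\UU_*$ is trace-free, and $|D\UU_*|$ is a positive multiple of $|\nu-1|r^{\nu-2}$. So there are a disc $B_*$ compactly contained in the cone, a unit vector $\vxi$ and $c_0>0$ such that
\[
\vxi\cdot D\UU\,\vxi\leq-c_0\ell^{\nu-2}\quad\text{on }\ell B_*\quad\text{for all small }\ell>0 .
\]
Fix $b\in\Cc(B_*)$ with $b\geq0$ and $\int b\dx=1$. For large integers $k$, take $\ell=k^{-1/2}$ and set
\[
S_k(\xx):=k\,b(k^{1/2}\xx)\,\vxi\otimes\vxi,\qquad\vzeta_k:=-\Leray\,\Div S_k,\qquad\beta:=\frac{2-\nu}4\in(0,1).
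\]
Then $S_k\geq0$, $\int_\Omega\tr S_k\dx=1$, and $\ip{\vzeta_k}{\vphi}=\int_\Omega S_k:D\vphi\dx$ for $\vphi\in\TT$ and for $\vphi=\UU$. Moreover,
\begin{equation}\label{eq:zeta}
\|\vzeta_k\|\leq Ck,\qquad\ip{\vzeta_k}{\UU}\leq-c_0k^{2\beta}.
\end{equation}

\emph{Step 3: A single pulse.} Let $t_k:=\sum_{l\geq k}l^{-1-\beta}$. Define $\vv_k:=\UU$ on $[0,t_{k+1}]$ and
\[
\vv_k(t):=\UU+\frac{t-t_{k+1}}{k}\,\vzeta_k\qquad\text{for }t\in[t_{k+1},t_k].
\]
On the latter interval, $\|\vv_k-\UU\|\leq Ck^{-1-\beta}$. Hence $F_k:=\UU\otimes\UU-\vv_k\otimes\vv_k$ satisfies $\|F_k\|_1\leq Ck^{-1-\beta}$. By \eqref{eq:steady}, Lemma~\ref{lemma:basic}(a) applies there with $R=k^{-1}S_k+F_k+|F_k|\,\Id\geq0$. It shows that $\vv_k$ is a relaxed solution on $[t_{k+1},t_k]$ with budget $E_0+C_1k^{-1}$, where $C_1$ does not depend on $k$. At the end of the pulse, \eqref{eq:zeta} gives
\[
E(\vv_k(t_k))\leq E_0-c_0k^{\beta-2}+Ck^{-2-2\beta}\leq E_0-\half c_0k^{\beta-2}
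\]
for large $k$. We switch the stress off at time $t_k$ and continue $\vv_k$ by Lemma~\ref{lemma:galerkin}. In this way $\vv_k$ becomes a relaxed solution on $[0,\infty)$ with budget
\[
e_k=E_0+C_1k^{-1}\,\mathbf{1}_{(t_{k+1},t_k]}-\half c_0k^{\beta-2}\,\mathbf{1}_{(t_k,\infty)}.
\]

\emph{Step 4: Earlier pulses pay for later ones.} For a large $k_0\geq2$, let
\[
\vv:=\UU+\sum_{k\geq k_0}k^{-2}(\vv_k-\UU),\qquad e:=E_0+\sum_{k\geq k_0}k^{-2}(e_k-E_0).
\]
Since $\sum_{k\geq k_0}k^{-2}<1$, Lemma~\ref{lemma:basic}(d) shows that $\vv$ is a relaxed solution with budget $e$, and $\vv(0)=\UU$. Clearly $e<E_0$ on $(t_{k_0},\infty)$. On $(t_{k+1},t_k]$ with $k\geq k_0$ we have
\[
e-E_0=C_1k^{-3}-\frac{c_0}2\sum_{l>k}l^{\beta-4}\leq C_1k^{-3}-\frac{c_0}6(2k)^{\beta-3},
\]
which is negative if $k_0$ is large enough. As $t_k\to0$, we conclude that $e(t)<E_0$ for all $t>0$. So $\vv$ is a relaxed solution with budget $E_0$, and $T_0(\vv)=0$. Corollary~\ref{cor:gluing}(b) now provides weak solutions $\uu_\theta$, $\theta\in[0,\frac14]$, with datum $\UU$ and energy $E_0-\theta\gamma(t)$ for all $t\geq0$. These energies are non-increasing and pairwise different at each $t>0$, which proves (b).
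\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Downward jumps of the energy enter our argument in three places. In Lemma~\ref{lemma:drop} they open a gap between the energy that the flow needs and the energy it is allowed to have. In the proof of Theorem~\ref{thm:existence} they let us continue a solution past the end of its interval of existence. In the proof of Theorem~\ref{thm:sector} they store the energy drawn from the strain near the corner, so that it is available at the next larger scale.

The wall is handled entirely by the choice of $X$. If one knew \eqref{eq:relaxed} only for smooth test fields, duality would represent the defect by a measure on $\overline\Omega$, which is the obstacle described in \cite{DW26}. Against all of $X$, the same inequality places the defect in the closure of the \emph{integrable} stresses modulo $N$. One cannot simply pass from smooth fields to $X$ by weak-$*$ approximation, because $\kappa$ is only lower semicontinuous along such limits. This is why Lemma~\ref{lemma:galerkin} uses all finite-dimensional subspaces of $X$ rather than a single sequence of them.

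Finally, we point out what has not been shown. The construction controls the velocity only in $L^2$. We therefore obtain no local energy inequality, and Theorem~\ref{thm:sector} makes no claim about uniqueness among solutions of bounded vorticity. Nor do we know whether the solutions of Theorem~\ref{thm:existence} can be chosen as limits of viscous flows.

\end{document}
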